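# A short proof of McMullen's conjecture on virtual homological eigenvalues

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yi Liu proved that every surface automorphism of positive mapping-class entropy lifts to a finite cover with a homological eigenvalue outside the unit circle. We give a short proof that does not use virtual specialness or Markov partitions. If all virtual homological eigenvalues are roots of unity, Galois conjugation gives an identity between twisted Lefschetz numbers. For the adjoint holonomy representation of a hyperbolic mapping torus, this identity contradicts Weil's local rigidity theorem. For pseudo-Anosov maps of closed surfaces, the proof also shows that the required cover occurs in every principal congruence tower.

## 1. Introduction

Surfaces are compact, connected and orientable, possibly with boundary. Covers are connected. An *automorphism* is an orientation-preserving self-homeomorphism.

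For an automorphism $f$ of a surface $S$, let $r(f)$ be the spectral radius of $f_*$ on $H_1(S;\mathbb C)$, with $r(f)=1$ if this space is zero. The *mapping-class entropy* $\operatorname{ent}(f)$ is the infimum of the topological entropies of the automorphisms isotopic to $f$.

**Theorem 1** (Liu [Li, Theorem 1.2]). *An automorphism $f$ of a surface $S$ has a lift $f'$ to a finite cover with $r(f')>1$ if and only if $\operatorname{ent}(f)>0$.*

### Previous results

The statement was conjectured by McMullen, who showed that the numbers $r(f')$ need not approach the dilatation of a pseudo-Anosov map [M]. Koberda [Kb] showed that the homology of finite covers detects nontrivial mapping classes. Sun [Su] reformulated the conjecture in terms of Mahler measures of Alexander polynomials. I know of two earlier proofs.

* Liu [Li] proves the full theorem. He uses hyperbolization, Agol's virtual specialness theorem, Wise's special quotient theorems, virtual retractions and Sun's criterion. These are combined with a theory of "clusters", built from Markov partitions and Fried's cone of homology directions.
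* Hadari [H] independently proves the theorem for surfaces with nonempty boundary, using train tracks, extremal subgraphs and nilpotent covers. His argument does not cover closed surfaces. It does give solvable covers for pseudo-Anosov maps, and it applies to fully irreducible automorphisms of free groups. We do not reprove these two additions.

### What is new

We give a new and much shorter proof of Theorem 1 in full. In the essential case it yields a more precise statement, which to my knowledge is also new.

Let $f$ be a pseudo-Anosov automorphism of a closed surface $S$ of genus at least 2. Its mapping torus $M_f$ is hyperbolic. Compose the holonomy with the adjoint action on $\mathfrak{sl}_2(\mathbb C)$ to obtain
$$\rho\colon \pi_1M_f\longrightarrow \mathrm{PSL}_2(\mathbb C)\longrightarrow \mathrm{GL}_3(\mathbb C).$$
Choose any finitely generated subring $\Lambda\subset\mathbb C$ with $\rho(\pi_1M_f)\subset \mathrm{GL}_3(\Lambda)$, and any maximal ideal $\mathfrak p$ of $\Lambda$. Let $S_k\to S$ be the finite cover corresponding to the kernel of $\pi_1S\to \mathrm{GL}_3(\Lambda/\mathfrak p^k)$.

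**Theorem 2.** *The map $f$ lifts to every $S_k$. For all sufficiently large $k$, every lift $f'$ of $f$ to $S_k$ has $r(f')>1$.*

The new steps are Proposition 4 and its combination with local rigidity in Section 4.

The trace formula of Lemma 3 goes back to Reidemeister and Wecken; see [F, J]. Fried's version of it is also used in [Li]. Turning information about roots of unity into an identity by Galois conjugation is in the spirit of the Ihara–Serre–Tate theorem on torsion points of curves [La]. The use of congruence quotients of a linear group goes back to Mal'cev and Platonov. The reduction to closed surfaces in Section 5 follows the last section of [Li], and is proved here in full.

### Results used

Apart from textbook algebra and topology, we use four classical theorems.

**(A) Hyperbolization of mapping tori** (Thurston; see [O]). The mapping torus of a pseudo-Anosov automorphism of a closed surface of genus at least 2 is a closed orientable hyperbolic 3-manifold.

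Every nontrivial element $g$ of its fundamental group is therefore loxodromic. So $\rho(g)$ has eigenvalues $1,\mu_g,\mu_g^{-1}$ with $|\mu_g|>1$.

**(B) Local rigidity** (Weil [W]; see also [MP, §2]). If $M$ is a closed orientable hyperbolic 3-manifold with adjoint holonomy representation $\rho$, then $H^1(M;\rho)=0$.

It follows that $H^i(M;\rho)=0$ for all $i$. Indeed, $H^0=0$ because $\pi_1M$ is nonabelian, whereas a nonzero vector of $\mathfrak{sl}_2(\mathbb C)$ has abelian stabilizer in $\mathrm{PSL}_2(\mathbb C)$. The Killing form makes $\rho$ self-dual, so Poincaré duality gives degrees 2 and 3.

**(C) The Nielsen–Thurston classification** ([FLP, Exposés 9–11]; for entropy see also [Kj, Corollary 10]).

* If $\operatorname{ent}(f)=0$, a positive power of $f$ is isotopic to a *multitwist*: a possibly empty product of powers of Dehn twists along disjoint curves.
* If $\operatorname{ent}(f)>0$ and $S$ is a torus, then $r(f)>1$.
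* If $\operatorname{ent}(f)>0$ and $S$ is not a torus, then after isotopy a positive power of $f$ preserves a $\pi_1$-injective subsurface $\Sigma$ with $\chi(\Sigma)<0$, and its restriction to $\Sigma$ is isotopic to a pseudo-Anosov map.

**(D) Subgroup separability** (Scott [Sc]). Every finitely generated subgroup of a surface group is an intersection of subgroups of finite index.

Only (A) and (B) are needed for Theorem 2.

## 2. Lifts

Since $f_*$ is invertible over $\mathbb Z$, we have $r(f)\ge1$. By Kronecker's theorem, $r(f)=1$ exactly when all eigenvalues of $f_*$ are roots of unity.

Let $S'\to S$ be a finite cover. The group $\pi_1S$ has finitely many subgroups of each index, so some power $f^n$ with $n\geq1$ has a lift $h$ to $S'$. Put
$$r(f,S')=r(h)^{1/n}.$$
This does not depend on $n$ or $h$. Indeed, if $h_1,h_2$ lift the same map, then all the maps $h_1^{-j}h_2^{j}$ lie in the finite deck group. Two of them coincide, so $h_1^j=h_2^j$ for some $j\ge1$.

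A finite covering is surjective on $H_1(\,\cdot\,;\mathbb C)$. Hence $r(f,S'')\ge r(f,S')$ whenever $S''$ is a finite cover of $S'$.

Call $f$ **cyclotomic** if $r(f,S')=1$ for every finite cover $S'$. This property is unchanged if $f$ is isotoped or replaced by a positive power, and it passes to lifts. Every finite cover is covered by a characteristic finite cover, to which $f$ itself lifts. Thus $f$ is cyclotomic exactly when every lift $f'$ of $f$ to a finite cover has $r(f')=1$.

Theorem 1 therefore says that *$f$ is cyclotomic if and only if $\operatorname{ent}(f)=0$.*

## 3. A Galois identity for twisted Lefschetz numbers

In this section $f$ is any automorphism of a closed surface $S$ of genus at least 2. Let $\pi=\pi_1S$ act on the universal cover $\widetilde S$, and choose a lift $F$ of $f$ to $\widetilde S$. Define $\varphi\in\operatorname{Aut}(\pi)$ by $F(gx)=\varphi(g)F(x)$. Then
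$$G:=\pi_1M_f=\pi\rtimes\langle t\rangle,\qquad t^{-1}gt=\varphi(g).$$

Fix a finite cell structure on $S$. The cellular chain complex $C_*$ of $\widetilde S$ consists of finitely generated free left $\mathbb Z[\pi]$-modules. An equivariant cellular approximation of $F$ gives a chain map $\tau$ with $\tau(gc)=\varphi(g)\tau(c)$.

For a left $G$-module $V$, the complex $\operatorname{Hom}_\pi(C_*,V)$ computes $H^*(S;V)$. The usual monodromy operator $T$ on $H^*(S;V)$ is induced by
$$(T\omega)(c)=t\cdot\omega(\tau c).$$
It is natural in $V$, and it equals $f^*$ when $G$ acts trivially on $V$. For each $n\ge1$ it appears in the Wang exact sequence
$$H^i(M_{f^n};V)\longrightarrow H^i(S;V)\xrightarrow{\;T^n-1\;}H^i(S;V)\longrightarrow H^{i+1}(M_{f^n};V).\tag{1}$$

For a finite-dimensional complex representation $V$ of $G$ and $m\ge1$, put
$$L_m(V)=\sum_i(-1)^i\operatorname{tr}\big(T^m\mid H^i(S;V)\big).$$

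**Lemma 3.** *For each $m\geq1$ there is a finitely supported function $a_m\colon G\to\mathbb Z$, with support in the coset $t^m\pi$, such that*
$$L_m(V)=\sum_{g\in G}a_m(g)\operatorname{tr}(g\mid V)$$
*for every finite-dimensional complex representation $V$ of $G$.*

*Proof.* Choose a $\mathbb Z[\pi]$-basis $e_1,\dots,e_{n_i}$ of $C_i$ and write $\tau e_u=\sum_v b_{uv}e_v$. Evaluation on this basis identifies $\operatorname{Hom}_\pi(C_i,V)$ with $V^{n_i}$. The operator $T$ becomes multiplication by the matrix $A_i=(t\,b_{uv})$ over $\mathbb Z[G]$, which does not depend on $V$. Define $a_m$ by
$$\sum_g a_m(g)\,g=\sum_i(-1)^i\sum_u(A_i^m)_{uu}.$$
The entries of $A_i^m$ are supported in $t^m\pi$. The formula holds because the alternating sum of traces is the same on cochains as on cohomology. ∎

**Proposition 4.** *Suppose that $f$ acts unipotently on $H_1(S;\mathbb Z)$. Let $p$ be a prime, let $q\colon G\to Q$ be a homomorphism to a finite $p$-group, and let $S'\to S$ correspond to $K=\pi\cap\ker q$. Suppose that $r(f,S')=1$. Then*
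$$\sum_g a_m(g)\,\theta\big(q(g)\big)=\sum_g a_1(g)\,\theta\big(q(g)^m\big)\tag{2}$$
*for every $m\geq1$ prime to $p$ and every conjugation-invariant function $\theta$ from $Q$ to an abelian group.*

*Proof.* Let $G$ act on $\mathbb Z[Q]$ by left multiplication through $q$, and put $H=H^*(S;\mathbb Z[Q])$.

*Step 1: $H$ is free abelian, and the eigenvalues of $T$ on $H$ are roots of unity.*

Since $K$ is normal in $G$, the map $F$ descends to a lift $f'$ of $f$ to $S'$. As a $\pi$-module, $\mathbb Z[Q]$ is a direct sum of copies of $\mathbb Z[\pi/K]$. Taking the coefficient of the identity element identifies $\operatorname{Hom}_\pi(C_*,\mathbb Z[\pi/K])$ with the cochain complex $\operatorname{Hom}_K(C_*,\mathbb Z)$ of $S'$. So $H$ is a direct sum of copies of $H^*(S';\mathbb Z)$.

For $d=|Q|$, the element $t^d$ acts trivially on $\mathbb Z[Q]$, and so $T^d\omega=\omega\circ\tau^d$. Thus $T^d$ acts on each copy by $(f'^*)^d$. Now apply $r(f')=1$ and Kronecker's theorem.

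*Step 2: these roots of unity have $p$-power order.*

Since $Q$ is a $p$-group, $\mathbb F_p[Q]$ has a filtration by $G$-submodules whose successive quotients are the trivial module $\mathbb F_p$. By hypothesis, $T=f^*$ is unipotent on $H^*(S;\mathbb F_p)$. The long exact coefficient sequences show inductively that $T$ is unipotent on $H^*(S;\mathbb F_p[Q])$. This last group is $H/pH$, by the universal coefficient theorem and the freeness of $H$.

Hence the characteristic polynomial of $T$ on $H$ is congruent modulo $p$ to a power of $x-1$. Every cyclotomic polynomial $\Phi_n$ dividing it must then satisfy $p\mid\Phi_n(1)$. This happens only for $n\in\{1,p,p^2,\dots\}$.

*Step 3: Galois conjugation.*

Choose a power $N$ of $p$ that is divisible by $|Q|$ and by the orders of all these eigenvalues. Since $p\nmid m$, the field $\mathbb Q(e^{2\pi i/N})$ has an automorphism $\sigma$ that raises every $N$-th root of unity to its $m$-th power.

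Let $V$ be an irreducible complex representation of $Q$, with character $\theta$. It is a direct summand of $\mathbb C[Q]$, so the eigenvalues of $T$ on $H^*(S;V)$ are $N$-th roots of unity. So are the eigenvalues of each $x\in Q$ on $V$. Therefore
$$L_m(V)=\sigma\big(L_1(V)\big)\qquad\text{and}\qquad \theta(x^m)=\sigma\big(\theta(x)\big).$$
As $\sigma$ fixes the integers $a_1(g)$, Lemma 3 gives (2) for this $\theta$.

Irreducible characters span the complex class functions on $Q$. So (2) holds for the indicator function of each conjugacy class, where it is an equality of integers. These equalities give (2) for class functions with values in any abelian group. ∎

## 4. Proof of Theorem 2

Keep the notation of Section 3, with $f$ now pseudo-Anosov.

The ring $\Lambda$ is a finitely generated integral domain. Hence $\Lambda/\mathfrak p$ is a finite field, say of characteristic $p$, and each $\Lambda/\mathfrak p^k$ has $p$-power order. Krull's intersection theorem gives $\bigcap_k\mathfrak p^k=0$.

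Let $G(k)$ be the kernel of $G\to\mathrm{GL}_3(\Lambda/\mathfrak p^k)$. The quotient $G(1)/G(k)$ is a finite $p$-group, because it embeds in the group $I+\mathrm M_3(\mathfrak p/\mathfrak p^k)$. The subgroup $\pi\cap G(k)$ is normal in $G$, so $F$ descends to a lift $f_k$ of $f$ to $S_k$.

By Section 2, all lifts of $f$ to $S_k$ have spectral radius $r(f,S_k)$, and this number is nondecreasing in $k$. It therefore suffices to derive a contradiction from the assumption
$$r(f,S_k)=1\quad\text{for all }k\geq1.\tag{3}$$

**Normalization.** By (3) we can choose $n\ge1$ such that $f_1^n$ is unipotent on $H_1(S_1;\mathbb Z)$ and $t^n\in G(1)$. Replace
$$(S,\ f,\ F,\ \pi,\ t)\qquad\text{by}\qquad (S_1,\ f_1^n,\ F^n,\ \pi\cap G(1),\ t^n).$$
This replaces $M_f$ by a finite cover and $\rho$ by its restriction. The surfaces $S_k$ are unchanged, and (3) still holds.

We may thus assume that $f$ is unipotent on homology and that the image $Q_k$ of $G$ in $\mathrm{GL}_3(\Lambda/\mathfrak p^k)$ is a $p$-group for every $k$. Lemma 3 for the trivial representation now gives
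$$\sum_g a_1(g)=2-b_1(S)=\chi(S)\neq0.\tag{4}$$

**From the finite quotients to $\rho$.** Fix $m\geq1$ prime to $p$. Apply Proposition 4 to $G\to Q_k$, taking $\theta$ to be the matrix trace $Q_k\to\Lambda/\mathfrak p^k$. We obtain
$$\sum_g a_m(g)\operatorname{tr}\rho(g)\equiv\sum_g a_1(g)\operatorname{tr}\rho(g^m)\pmod{\mathfrak p^k}.$$
Both sides are elements of $\Lambda$ that do not depend on $k$, so they are equal. By Lemma 3, the left side is $L_m(\rho)$.

Every $g$ in the support of $a_1$ lies in $t\pi$, and so is nontrivial. By (A), $\operatorname{tr}\rho(g^m)=1+\mu_g^m+\mu_g^{-m}$ with $|\mu_g|>1$. Using (4), we get
$$\chi(S)=L_m(\rho)-\sum_g a_1(g)\big(\mu_g^m+\mu_g^{-m}\big)\qquad\text{for all } m\geq 1\text{ prime to }p.\tag{5}$$

**The contradiction.** Apply (B) to the finite cover $M_{f^p}$ of $M_f$. It gives $H^*(M_{f^p};\rho)=0$. By (1), every eigenvalue $\lambda$ of $T$ on $H^*(S;\rho)$ therefore satisfies $\lambda^p\ne1$.

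Put $m=1+pj$ in (5), for $j=0,1,2,\dots$. Since $L_m(\rho)$ is a signed sum of the numbers $\lambda^m$, the result has the form
$$\chi(S)=\sum_{s=1}^{\ell}c_s\,z_s^{\,j}\qquad\text{for all }j\ge0.$$
Here the $c_s$ are constants, and each $z_s$ is one of the numbers $\lambda^p$ or $\mu_g^{\pm p}$. In particular, no $z_s$ equals 1.

Geometric sequences with distinct ratios are linearly independent, by the Vandermonde determinant. The left side has ratio 1, so $\chi(S)=0$. This contradicts (4). ∎

## 5. Proof of Theorem 1

**Lemma 5.** *Let $f$ be a cyclotomic automorphism of $S$.*

*(a) If $\Sigma\subset S$ is a $\pi_1$-injective subsurface with $f(\Sigma)=\Sigma$, then $f|_\Sigma$ is cyclotomic.*

*(b) Let $\bar S$ be the closed surface obtained by collapsing each boundary circle of $S$ to a point. Then the induced automorphism $\bar f$ of $\bar S$ is cyclotomic.*

*Proof.* (a) Let $\Sigma'\to\Sigma$ be a finite cover, corresponding to a subgroup $J\le\pi_1\Sigma$. By (D), some finite-index subgroup $K\le\pi_1S$ contains $J$ and omits a representative of each of the finitely many other cosets of $J$ in $\pi_1\Sigma$. Then $K\cap\pi_1\Sigma=J$. So $\Sigma'$ is a component of the preimage of $\Sigma$ in the cover $S'$ defined by $K$.

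Choose a lift $h$ to $S'$ of a positive power of $f$. After passing to a further power, $h$ preserves $\Sigma'$. Consider the $h$-equivariant map
$$H_1(\Sigma';\mathbb C)\to H_1(S';\mathbb C).$$
The eigenvalues of $h$ on its image are roots of unity, because $f$ is cyclotomic. Its kernel lies in the radical of the intersection form of $\Sigma'$. This radical is spanned by the boundary circles, which $h$ permutes, so $h$ has finite order on the kernel. Hence $r(f|_\Sigma,\Sigma')=1$.

(b) The map $S\to\bar S$ is surjective on $\pi_1$. So a finite cover $\bar S'$ of $\bar S$ pulls back to a connected finite cover $S'$ of $S$, and $\bar S'$ is obtained from $S'$ by collapsing its boundary circles. A lift of $f^n$ to $S'$ descends to a lift of $\bar f^n$ to $\bar S'$. Since $H_1(S';\mathbb C)\to H_1(\bar S';\mathbb C)$ is onto, $r(\bar f,\bar S')\le r(f,S')=1$. ∎

*Proof of Theorem 1.* Suppose first that $\operatorname{ent}(f)=0$. By (C), a positive power of $f$ is isotopic to a multitwist. Given any finite cover, a further power of this multitwist lifts to a multitwist of the cover. Multitwists act unipotently on homology, so $f$ is cyclotomic.

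Now suppose that $\operatorname{ent}(f)>0$, and assume for a contradiction that $f$ is cyclotomic. By (C), $S$ is not a torus. By (C) and Lemma 5(a), there is a cyclotomic pseudo-Anosov automorphism $f_0$ of a surface $\Sigma$ with $\chi(\Sigma)<0$. If $\Sigma$ is closed, this contradicts Theorem 2.

Otherwise $\pi_1\Sigma$ is free, hence residually finite, and the boundary loops have infinite order. Choose a normal subgroup of finite index that contains neither $c$ nor $c^2$ for any boundary loop $c$. In the corresponding cover $\Sigma'$, every boundary circle covers its image with degree at least 3. A positive power of $f_0$ lifts to a cyclotomic pseudo-Anosov automorphism $h$ of $\Sigma'$.

Collapse the boundary circles of $\Sigma'$. The invariant foliations of $f_0$ have at least one prong at each boundary circle, so the lifted foliations have at least three prongs at each collapsed point. Thus $\bar h$ is a pseudo-Anosov automorphism of a closed surface, which has genus at least 2 by the Euler–Poincaré formula. By Lemma 5(b), $\bar h$ is cyclotomic. This again contradicts Theorem 2. ∎
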